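# The Riemann zeta function and the sine process: orthogonal polynomials on the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_n$ be the monic polynomial of degree $n$ that minimizes $\int_T^{2T}|P(t)\zeta(1/2+it)|^2dt$. We prove that if $T(\log\log T)^{10}\le n=o(T\log T)$, then the zeros of $P_n$ obey the GUE law. Seen from a random point they converge to the sine process, with no restriction on the test functions. The polynomial itself converges to the microscopic limit of the characteristic polynomial of a Haar distributed unitary matrix. These results are unconditional.

The proof rests on a characterization of the sine process by Gaussian multiplicative chaos: every stationary point process of minimal intensity that carries a quadrature formula for critical chaos is the sine process.

## 1. Introduction

Random matrix theory predicts two layers of structure for the zeta function near a random point of the critical line. At distances much larger than the spacing of the zeros one should see Gaussian multiplicative chaos. At the spacing of the zeros one should see the sine process. In this article we show that the first layer alone forces the complete sine process to appear in a classical construction applied to $\zeta$. We begin with an informal account of the results and their background.

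Theorem 1.1 concerns the orthogonal polynomials of the weight $|\zeta(1/2+it)|^2$ on $[T,2T]$. Their zeros are deterministic, and are the eigenvalues of a self-adjoint matrix built from $\zeta$. We show that they have exactly the local statistics conjectured for the zeros of $\zeta$. The degree may be as large as any vanishing proportion of the number of zeta zeros in $[T,2T]$. To our knowledge, the sine process has not previously been obtained from $\zeta$ without either an unproved hypothesis or a restriction on the test functions. The theorem does not settle the GUE conjecture for the zeros of $\zeta$ themselves.

That conjecture goes back to Montgomery [Mo]. He and Rudnick and Sarnak [RS] verified it for test functions with restricted Fourier support. Such information does not determine the distribution of the gaps [LR], and the restriction remains under the Riemann hypothesis. (A proof of the hypothesis was recently announced, see [Ho]. We do not use it.) Chhaibi, Najnudel and Nikeghbali [CNN] constructed the random entire function that should be the microscopic limit of $\zeta$.

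On larger scales much more is known. Following predictions of Fyodorov and Keating [FK], Saksman and Webb [SW] proved that random shifts of $\zeta$ converge to a complex multiplicative chaos. They conjectured that $|\zeta|^2$ gives rise to critical chaos, and they singled out the microscopic limit as the main remaining difficulty. Harper [Ha] proved the corresponding upper bound for the mean square on typical unit intervals. Arguin, Bourgade and Radziwiłł [ABR] determined the order of the maximum on such intervals.

For a fixed positive continuous weight, the zeros of orthogonal polynomials of high degree are locally equally spaced. Eichinger, Lukić and Woracek [ELW] relate local limits of this kind to tangent measures of the weight. The work closest to ours is that of Chhaibi and Najnudel [CN]. They found that the exact chaos measure of the Gaussian free field on the circle has the recursion coefficients of the circular ensembles. Their identity is an essential input here. What we add is that its local consequence is universal: it needs only the tangent measure, it holds for every quadrature with the minimal density of nodes, and it applies to $|\zeta|^2$.

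### 1.1. Definitions and the main result on the microscopic scale

Let $P_n$ be the monic polynomial of degree $n$ that minimizes
$$\int_T^{2T}|P(t)\,\zeta(1/2+it)|^2\,dt .$$
It is the $n$th orthogonal polynomial of $|\zeta(1/2+it)|^2dt$ on $[T,2T]$. Its zeros are simple and lie in $(T,2T)$. They are the eigenvalues of multiplication by $t$, compressed to the subspace $\{P\zeta:\deg P<n\}$ of $L^2[T,2T]$. We unfold them by the usual substitution
$$t(\theta)=T(3-\cos\theta)/2 .$$

By the *sine process* $\Sigma$ we mean the determinantal point process with kernel $\frac{\sin((x-y)/2)}{\pi(x-y)}$. It has intensity $1/2\pi$. Put
$$\xi_\Sigma(z)=\lim_{R\to\infty}\prod_{y\in\Sigma,\ |y|\le R}\Big(1-\frac zy\Big).$$
Up to scaling and a deterministic exponential factor, this is the function of [CNN].

**Theorem 1.1.** *Let $n=n(T)$ satisfy $T(\log\log T)^{10}\le n=o(T\log T)$. Let $\vartheta$ be uniform on $[0,2\pi]$, and put $p_T(z)=P_n\big(t(\vartheta+z/2n)\big)$. Then, as $T\to\infty$:*

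**(i)** *The zero set $\Pi_T$ of $p_T$ converges in law to the sine process. In particular, if $t(\theta_j)$, $0<\theta_1<\dots<\theta_n<\pi$, are the zeros of $P_n$, then the empirical distribution of the gaps $\frac n\pi(\theta_{j+1}-\theta_j)$ converges to the GUE gap distribution.*

**(ii)** *The function $p_T(z)/p_T(0)$ converges in law to $\xi_\Sigma(z)$, locally uniformly on $\mathbb C$.*

### 1.2. The mesoscopic scale and a characterization of the sine process

Let $\mathsf W$ be a standard complex Brownian motion. Define independent Gaussian fields on $\mathbb R$ by
$$\mathsf Y_0(x)=\Re\int_0^1\frac{e^{-ixu}-1}{\sqrt u}\,d\mathsf W_u,\qquad \mathsf Y_j(x)=\Re\int_{e^{j-1}}^{e^j}\frac{e^{-ixu}}{\sqrt u}\,d\mathsf W_u\quad(j\ge1).$$
Put $\mathsf S_j=\mathsf Y_1+\dots+\mathsf Y_j$, and
$$\lambda_m(dx)=\sqrt m\,e^{2\mathsf S_m(x)-m}dx,\qquad w(x)=(1+x^2)^{-3}.$$
For random measures on $\mathbb R$, we write $\nu_k\Rightarrow\nu$ if the finite measures $w\nu_k$ converge in law to $w\nu$ in the weak topology.

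**Lemma 1.2.** *There is a random measure $\eta$, almost surely charging every interval, such that $e^{2\mathsf Y_0}\lambda_m\Rightarrow\eta$. For real $c\ne0$, the image of $\eta$ under $x\mapsto cx$ has the law of $\eta$ up to a random constant factor.*

The measure $\eta$ is the scale invariant critical chaos. We say that $f$ has *spectrum* in $(-a,a)$ if $\int f(x)e^{-iux}dx$ has compact support in that interval.

**Theorem 1.3.** *Let $\Pi$ be a stationary point process of intensity at most $1/2\pi$, defined on the same probability space as $\eta$. Suppose that almost surely $\Pi$ carries a positive measure $\sigma$ with $\int w\,d\sigma<\infty$ and*
$$\int f\,d\sigma=\int f\,d\eta\quad\text{for all Schwartz functions } f \text{ with spectrum in }(-1,1).\tag{1.1}$$
*Then $\Pi$ is the sine process.*

Nothing is assumed about how the quadrature $\sigma$ is chosen. The arithmetic input is a mesoscopic form of the critical conjecture in [SW], with control of the tails.

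**Proposition 1.4.** *Let $(\log\log T)^{10}\le N=o(\log T)$. There are functions $c_T$, positive almost everywhere, with the following property. If $\tau/T$ has a fixed probability density on $[1,2]$, then*
$$\nu_T(dx):=c_T(\tau)\,|\zeta(1/2+i\tau+ix/N)|^2\,\mathbf 1\{\tau+x/N\in[T,2T]\}\,dx\ \Rightarrow\ \eta .$$

### 1.3. Outline of the proof

Section 2 identifies $\eta$ as the scaling limit of critical chaos on the circle.

In Section 3 we use [CN] to attach to $\eta$ an increasing phase function whose level sets modulo $2\pi$ are sine processes. A version of the Chebyshev–Markov–Stieltjes separation theorem shows that the phase grows by at most $2\pi$ between consecutive nodes of any quadrature. The intensity bound forces equality, so the nodes form a level set. The level is unknown and may depend on everything else. We therefore prove that all level sets are simultaneously generic for the sine process, in the spirit of Furstenberg's theorem on skew products.

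Section 4 proves Proposition 1.4. Barrier events for $\zeta$ and their approximation by polynomials are ideas from [Ha, ABR], and the truncated second moment follows the pattern of [Be]. Section 5 deduces Theorem 1.1.

### 1.4. Further comments and a conjecture

The condition $n=o(T\log T)$ keeps the scale of $P_n$ above the spacing of the zeros of $\zeta$. The lower bound on $n$ lets us ignore the small primes, and we have not optimized it.

The GUE appears because the exponent $2$ is critical for the chaos. The subcritical identities of [CN] suggest the following.

**Conjecture 1.5.** *For $0<b<2$, Theorem 1.1(i) holds for the weight $|\zeta(1/2+it)|^b$, with the process $\mathrm{Sine}_\beta$, $\beta=8/b^2$, as the limit.*

We do not prove this. Our method would need the subcritical mesoscopic conjecture of [SW], whereas Section 4 relies on $|\zeta|^2$ being a quadratic expression in Dirichlet polynomials.

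## 2. The limiting measure: proof of Lemma 1.2

Let $\gamma_1,\gamma_2,\dots$ be independent standard complex Gaussians. We use three known facts.

**(F1)** As $J\to\infty$, the measures
$$J^{-1}\sqrt{\log J}\,\exp\Big(2\Re\sum_{j\le J}\gamma_je^{-ij\theta}/\sqrt j\Big)d\theta$$
converge in law to a measure $\eta^\circ$ on the circle, which almost surely charges every arc. Convergence persists if finitely many modes are deleted [JS].

**(F2)** We have $\sup_m\mathbb E\,\lambda_m([0,1])^{1/2}<\infty$. This follows from the moment bounds of [DRSV] and Kahane's convexity inequality, since $2\mathsf S_m$ has covariance $2\log\min(e^m,|x-y|^{-1})+O(1)$ on $[0,1]$.

**(F3)** Let $f\ge0$. If the covariances of two continuous centred Gaussian fields $X$ differ by at most $\varepsilon$ on the support of $f$, then the two values of $\mathbb E\exp(-\int fe^{X-\mathbb EX^2/2}dx)$ differ by at most $\varepsilon$. This follows from Kahane's interpolation formula, because $u^2e^{-u}\le1$ for $u\geq0$.

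*Proof of Lemma 1.2.* For an integer $K\geq1$ put
$$\lambda_{K,m}(dx)=\sqrt m\,\exp\sum_{K<j\le Ke^m}\Big(2\Re\frac{\gamma_je^{-ijx/K}}{\sqrt j}-\frac1j\Big)dx .$$
By (F1) this has a limit in law $\lambda_{K,\infty}$ as $m\to\infty$. For $|\theta|\le\pi$ we have $\sum_{j\le u}e^{ij\theta}=\int_0^ue^{iv\theta}dv+O(1)$. Partial summation therefore gives, uniformly in $m$ and $|x|\le\pi K$,
$$\sum_{K<j\le Ke^m}\frac{\cos(jx/K)}j=\int_1^{e^m}\frac{\cos(xu)}u\,du+O(1/K).$$
By (F3), the Laplace functionals of $\lambda_{K,m}$ and $\lambda_m$ on a fixed compact set differ by $O(1/K)$, uniformly in $m$ and in the test function. The $\lambda_m$ are tight by (F2). Hence they converge in law, vaguely, to some $\lambda$, and $\lambda_{K,\infty}\to\lambda$ as $K\to\infty$. The uniformity in the test function also shows that $\lambda$ charges every interval.

Put $\eta=e^{2\mathsf Y_0}\lambda$, with independent factors. Since $\mathbb Ee^{2\mathsf Y_0(x)}\ll(1+|x|)^2$, Jensen's inequality and (F2) give
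$$\mathbb E\Big(\int_j^{j+1}we^{2\mathsf Y_0}d\lambda_m\Big)^{1/2}\ll(1+|j|)^{-2}.$$
This controls the tails, so $e^{2\mathsf Y_0}\lambda_m\Rightarrow\eta$.

The image of $\eta^\circ$ under $\theta\mapsto K\theta$, for $|\theta|\le\pi$, is in law a random constant times
$$\eta_K=\exp\Big(2\Re\sum_{j\le K}\gamma_j\frac{e^{-ijx/K}-1}{\sqrt j}\Big)\lambda_{K,\infty}(dx),\qquad |x|\le \pi K.$$
The exponent is independent of $\lambda_{K,\infty}$ and converges in law, locally uniformly, to $2\mathsf Y_0$. Thus
$$\eta_K\to\eta\quad\text{in law, vaguely.}\tag{2.1}$$
Comparing $K$ with $\lfloor|c|K\rfloor$, and using the reflection symmetry of $\eta^\circ$, gives the last assertion. ∎

## 3. Quadratures of critical chaos: proof of Theorem 1.3

Let $\Phi_j$ be the monic orthogonal polynomials of $\eta^\circ$, and let $\Phi_j^*(z)=z^j\overline{\Phi_j(1/\bar z)}$. They satisfy $\Phi_{j+1}=z\Phi_j-\bar\alpha_j\Phi_j^*$. The function $B_K=z\Phi_{K-1}/\Phi_{K-1}^*$ is a Blaschke product of degree $K$. We need four further facts.

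**(F4)** The $\alpha_j$, $j\ge0$, are independent and rotation invariant, and $|\alpha_j|^2$ has the law $\mathrm{Beta}(1,j+1)$. This is the critical case of the main theorem of [CN]. The usual constructions of critical chaos agree up to constants [APS, Po].

**(F5)** If $\upsilon$ is uniform on the unit circle and independent of these $\alpha_j$, then the solutions of $\upsilon B_K=1$ are distributed as the eigenvalues of a Haar unitary $K\times K$ matrix [KN, KS].

**(F6)** For each $|\omega|=1$, the solutions of $B_K=\omega$ carry a positive measure that agrees with $\eta^\circ$ on trigonometric polynomials of degree less than $K$. This is Szegő quadrature [Si, Section 2.2].

**(F7)** Write the eigenvalues in (F5) as $e^{ix_j/K}$ with $|x_j|\le\pi K$, and put
$$A_K(z)=\prod_j\frac{\sin((x_j-z)/2K)}{\sin(x_j/2K)}.$$
Then $(\{x_j\},A_K)\to(\Sigma,\xi_\Sigma)$ in law, with locally uniform convergence of the functions [CNN].

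We also recall that the sine process is ergodic. Its number of points in $[0,x]$ is a sum of independent Bernoulli variables with variance $O(\log(2+|x|))$. So almost surely its counting function is $x/2\pi+O(|x|^{1/4})$. Integration by parts in $\sum_y\log|1-z/y|$ and in $\sum_y(y-z)^{-1}$ gives
$$\log|\xi_\Sigma(z)|\le\tfrac12|\Im z|+O(1+|z|^{1/3}),\qquad -\frac{\xi_\Sigma'}{\xi_\Sigma}(iR)\to\frac i2\quad(R\to\infty).\tag{3.1}$$
The first bound is obtained for $|\Im z|\ge1$, and extends to all $z$ because $|\xi_\Sigma|$ increases with $|\Im z|$.

**Lemma 3.1.** *One can couple $\eta$ with a stationary process $\Theta=e^{i\psi}$, where $\psi$ is continuous and strictly increasing, so that the following hold for each fixed $|\omega|=1$.*

**(a)** *The set $\Sigma_\omega=\Theta^{-1}(\omega)$ is a sine process.*

**(b)** *Almost surely, for all consecutive points $a<b$ of $\Sigma_\omega$, the function*
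$$f_{a,b}(x)=\frac{\xi_{\Sigma_\omega}(x)^2}{(x-a)(x-b)}$$
*is $\eta$-integrable and satisfies $\int f_{a,b}\,d\eta\le0$.*

*Proof.* Put $\Theta_K(x)=\upsilon B_K(e^{ix/K})=e^{i\psi_K(x)}$. This process is stationary, and $\psi_K$ is increasing.

We first prove tightness. The recursion for $\Phi_j$ gives, on the unit circle,
$$|B_{j+2}'|=1+Q_j|B_{j+1}'|,\qquad Q_j=\frac{1-|\alpha_j|^2}{|1-\alpha_jB_{j+1}|^2}.$$
At a fixed point, (F4) shows that $Q_j$ is independent of $\alpha_0,\dots,\alpha_{j-1}$. Its $L^{3/2}$ norm is finite and equals $1+\frac1{2j}+O(j^{-2})$ for $j\ge1$. Minkowski's inequality then gives $\|B_K'(1)\|_{3/2}\ll K$, that is, $\mathbb E\,\psi_K'(x)^{3/2}\ll1$. So the $\Theta_K$ are tight for locally uniform convergence. Using (2.1), let $(\eta,\Theta)$ be a subsequential limit of $(\eta_K,\Theta_K)$.

Each $\Theta_K$ lies in the unit ball of $H^\infty$ of the upper half plane, and hence so does $\Theta$. By (F5) and (F7), the probability that $\psi(R)-\psi(0)\ge2\pi$ tends to $1$ as $R\to\infty$. A nonconstant $H^\infty$ function is not constant on any boundary interval, so $\psi$ is strictly increasing. The level sets of $\Theta_K$ therefore converge to those of $\Theta$, which gives (a).

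For (b), form $A_K$ from the level set $\Theta_K^{-1}(\omega)$. By Skorokhod's theorem we may assume that $\eta_K$, $\Theta_K$ and $A_K$ converge almost surely. Let $a_K\to a$ and $b_K\to b$ be consecutive zeros of $A_K$. The function
$$f_K(x)=\frac{A_K(x)^2}{4K^2\sin((x-a_K)/2K)\,\sin((x-b_K)/2K)}$$
is a trigonometric polynomial in $x/K$ of degree $K-1$ that vanishes on the level set. Hence $\int f_K\,d\eta_K=0$ by (F6). Moreover $f_K\ge0$ on $[-\pi K,\pi K]\setminus(a_K,b_K)$, and $f_K\to f_{a,b}$ locally uniformly. Fatou's lemma gives (b). ∎

**Lemma 3.2.** *Let $F(\Lambda)=\exp(-\sum_{y\in\Lambda}\varphi(y))$, where $\varphi\ge0$ is smooth and compactly supported. Almost surely, for all $|\omega|=1$ simultaneously,*
$$\frac1R\int_0^RF(\Sigma_\omega-x)\,dx\to\mathbb EF(\Sigma).$$

*Proof.* By ergodicity of the sine process, the claim holds for all $\omega$ in a fixed countable dense set.

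Let $I$ be a short closed arc with endpoints $\omega$ and $\omega'$. Each component of $\Theta^{-1}(I)$ has one endpoint in $\Sigma_\omega$ and the other in $\Sigma_{\omega'}$. Hence
$$\int_0^R|F(\Sigma_\omega-x)-F(\Sigma_{\omega'}-x)|\,dx\le\|\varphi'\|_1\,\big|\Theta^{-1}(I)\cap[0,R]\big|+O_\varphi(1).$$
By the ergodic theorem, the distribution of the values of $\Theta$ on $[0,R]$ converges almost surely. The limit $\varrho$ is the conditional law of $\Theta(0)$ given the invariant $\sigma$-field. It suffices to show that $\varrho$ has no atoms.

The set $\mathcal A$ of atoms of $\varrho$ is countable, and is unchanged when $\Theta$ is translated. Since $\psi$ is strictly increasing,
$$\mathbb E\varrho(\mathcal A)=\mathbb P(\Theta(0)\in\mathcal A)=\mathbb E\,\big|\Theta^{-1}(\mathcal A)\cap[0,1]\big|=0.\qquad∎$$

*Proof of Theorem 1.3.* Say that a configuration *interlaces* $\Theta$ if it meets every compact interval on which $\psi$ increases by more than $2\pi$. This is a closed condition on the pair.

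*Step 1: interlacing.* Fix $0<c<1$ and apply $x\mapsto cx$ to $\Pi$, $\sigma$ and $\eta$. By Lemma 1.2, $c\Pi$ then carries a measure, again called $\sigma$, that satisfies (1.1) for a copy of $\eta$ and for spectra in $(-1/c,1/c)$. Extend the probability space so that this copy is coupled with $\Theta$ as in Lemma 3.1. We claim that $c\Pi$ interlaces $\Theta$ almost surely.

It suffices to show that $c\Pi$ meets $[a,b]$ whenever $a<b$ are consecutive in $\Sigma_\omega$, for $\omega$ in a countable dense set. Let
$$\phi(x)=\prod_{j\ge1}\Big(\frac{\sin(x/j^2)}{x/j^2}\Big)^2 .$$
This function has exponential type. It satisfies $\phi(0)=1$, and on the real line $0\le\phi\le1$ and $\phi(x)\ll e^{-c_0\sqrt{|x|}}$ for some $c_0>0$. By (3.1) and the Paley–Wiener theorem, $f_{a,b}(x)\phi(\varepsilon x)$ is a Schwartz function with spectrum in $(-1/c,1/c)$ when $\varepsilon$ is small.

Suppose that $\sigma([a,b])=0$. Then $f_{a,b}\ge0$ $\sigma$-almost everywhere. Fatou's lemma and dominated convergence give
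$$\int f_{a,b}\,d\sigma\le\lim_{\varepsilon\to0}\int f_{a,b}(x)\phi(\varepsilon x)\,\eta(dx)=\int f_{a,b}\,d\eta\le0 .$$
So $\sigma$ is carried by $\Sigma_\omega\setminus\{a,b\}$. The nonnegative function
$$\frac{\xi_{\Sigma_\omega}(x)^2\,\phi(\varepsilon x)}{(x-a)^2(x-b)^2}$$
is also an admissible test function. Its $\sigma$-integral is zero and its $\eta$-integral is positive. This contradiction proves the claim.

*Step 2: a stationary coupling.* Let $c\uparrow1$ and take a subsequential limit in law. This gives a coupling in which $\Pi$ interlaces $\Theta$. Translate both by a common uniform point of $[0,R]$, and take a subsequential limit as $R\to\infty$. The marginal laws do not change, so we may assume that the pair $(\Pi,\Theta)$ is stationary.

*Step 3: equality.* List the points of $\Pi$ in order, with multiplicity, as $(y_j)_{j\in\mathbb Z}$. By interlacing,
$$\mathcal D=\sum_j\big(2\pi-\psi(y_{j+1})+\psi(y_j)\big)\delta_{y_j}$$
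is a nonnegative stationary random measure. The sum telescopes, so
$$\mathcal D([0,R])\le2\pi\,\Pi([0,R])-\psi(R)+\psi(0)+4\pi\le2\pi\,\Pi([0,R])-2\pi\,\Sigma_1([0,R])+6\pi .$$
The intensity bound gives $\mathbb E\mathcal D([0,R])\le6\pi$ for every $R$, and hence $\mathcal D=0$.

Thus $\Pi=\Sigma_\omega$ for some random $\omega$. Stationarity of $\Pi$ and Lemma 3.2 give $\mathbb EF(\Pi)=\mathbb EF(\Sigma)$. These Laplace functionals determine the law. ∎

## 4. The mesoscopic limit of $|\zeta|^2$: proof of Proposition 1.4

### 4.1. Notation and mean values

Put $L=\log T$. Let $m$ be the largest integer with $m+\log^{30}m\le\log(L/N)$, and set
$$X=\exp(Ne^m),\qquad e^s=L/\log X,\qquad r=\lceil\log^{20}m\rceil .$$
Then $m\to\infty$, $s=\log^{30}m+O(1)$ and $N\ge m^{10}$.

We consider functions of unimodular variables $z_p$, indexed by the primes and extended completely multiplicatively to $z(j)$. A *polynomial of length at most $Y$* is a linear combination of the $z(j)\overline{z(k)}$ with $j,k\le Y$. We use two laws for the $z_p$.

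- Under $\mathbf P$ they are independent and uniform. We write $\|\cdot\|$ for the norm of $L^2(\mathbf P)$.
- Under $\mathbb P^*$ we have $z_p=p^{-i\tau}$, where $\tau/T$ has a fixed density with compactly supported Fourier transform.

Distinct integers $j,k\le Y$ satisfy $|\log(j/k)|\ge1/Y$. So for large $T$,
$$\mathbb E^*F=\mathbf EF\quad\text{for every polynomial }F\text{ of length at most }T^{1-1/m}.\tag{4.1}$$
Every probability density is an $L^1$ limit of densities of the above kind. Hence a convergence in law or in probability that holds for every choice of $\mathbb P^*$ also holds for the $\tau$ of the proposition.

The prime number theorem gives, for $|u|\le1$ and $1\le A<B$,
$$\sum_{A<\log p\le B}p^{-1-iu}=\int_A^Be^{-iuv}\frac{dv}v+O(e^{-c\sqrt A}).\tag{4.2}$$

We also need a maximal inequality. Let $\Lambda(x)=\sum_{p\le Y}c_pz_pp^{-ix/N}$ with $\sum|c_p|^2\le V$, and suppose $Y^l\le\sqrt T$. Then
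$$\mathbb P^*\Big(\sup_{|x|\le m}|\Lambda(x)|>a\Big)\ll m\Big(1+\frac{l\log Y}N\Big)\frac{l!\,V^l}{a^{2l}}.\tag{4.3}$$
To see this, apply $\sup|g|^2\le\int_{-m}^m(|g|^2+2|gg'|)$ to $g=\Lambda^l$. Then use (4.1) together with $\|g\|^2\le l!\,V^l$ and $\|g'\|\le(l\log Y/N)\|g\|$.

Finally, define
$$Y_0(x)=\Re\sum_{\sqrt N<\log p\le N}\frac{z_p(p^{-ix/N}-1)}{\sqrt p},\qquad Y_j(x)=\Re\sum_{Ne^{j-1}<\log p\le Ne^j}\frac{z_pp^{-ix/N}}{\sqrt p},$$
and put $S_j=Y_1+\dots+Y_j$. We also write
$$\zeta_{a,b}(x)=\prod_{a<p\le b}(1-z_pp^{-1/2-ix/N})^{-1},\qquad Z(x)=\frac{\zeta_{1,X}(x)}{\zeta_{1,e^N}(0)} .$$

### 4.2. Separating the small and the large primes

**Lemma 4.1.** *There are polynomials $M$ and $\widetilde Z(x)$ in the $z_p$ with $p\le X$, of length $T^{o(1)}$ and with constant term $1$, such that for all real $x$,*
$$\|Z(x)\|\ll e^{m/2}(1+|x|)^2,\qquad\|Z'(x)\|\ll e^m\|Z(x)\|,$$
$$\|M\zeta_{1,X}(x)-Z(x)\|+\|\widetilde Z(x)-Z(x)\|\ll e^{-m}\|Z(x)\| .$$
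*Moreover $\sup_{|x|\le m}\big|\log|\widetilde Z(x)|-Y_0(x)-S_m(x)\big|\to0$ in $\mathbb P^*$-probability.*

*Proof.* By independence,
$$\|Z(x)\|^2=\prod_{p\le e^N}\Big(1+\frac{|p^{-ix/N}-1|^2}{p-1}\Big)\prod_{e^N<p\le X}\Big(1-\frac1p\Big)^{-1},$$
and Mertens' estimates give the first bound. Under the law tilted by $|Z(x)|^2$, the quotient $Z'/Z$ is a sum of independent terms with means $O(\log p/Np)$ and variances $O(\log^2p/N^2p)$. This gives the second bound.

Group the primes into the blocks $e^{-j-1}\log X<\log p\le e^{-j}\log X$, $j\ge0$. Let $F$ be the part of $Z(x)$, of $\zeta_{1,X}(x)$ or of $\zeta_{1,e^N}(0)^{-1}$ that comes from block $j$. Let $\Lambda$ be the linear part of $F$ in the $z_p$, and let $\widetilde F$ be the part of total degree at most $(m+j)^2$.

For $|\lambda|\le6/5$ we have $\log F(\lambda z)=\lambda\Lambda+O(1)$. Cauchy's estimate therefore gives
$$|F-\widetilde F|\ll(5/6)^{(m+j)^2}e^{6|\Lambda|/5},\qquad|F|\gg e^{-|\Lambda|}.\tag{4.4}$$
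Define $\widetilde Z(x)$ and $M$ by truncating in this way each block of $Z(x)$ and of $\zeta_{1,e^N}(0)^{-1}$, respectively. Their length is $X^{O(m^2)}=T^{o(1)}$.

Each $\Lambda$ is subgaussian with bounded variance. If $F_1$ is a second such factor on the same block, or is $1$, then $\|FF_1\|\ge1$. Hence (4.4) gives
$$\|(F-\widetilde F)F_1\|\ll(5/6)^{(m+j)^2}\|FF_1\|.$$
Expanding the product over the independent blocks proves the third bound.

By (4.3) with $l=a=m+j$, with probability $1-o(1)$ we have $|\Lambda|\le2(m+j)$ for all blocks and all $|x|\le m$. On this event (4.4) shows that $\widetilde Z/Z\to1$ uniformly.

The difference $\log|Z|-Y_0-S_m$ consists of the primes $p\le e^{\sqrt N}$ and the higher prime powers. Its value at $0$ is $O(e^{-N/2})$ in $L^2(\mathbb P^*)$, and its derivative at each point is $O(N^{-1/2})$ in that norm. Since $m/\sqrt N\to0$, the last assertion follows. ∎

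Call a smooth function $v$ *admissible* if it is supported in $[-1,3/5]$ and $v^{(k)}\ll_km^k$ for all $k\ge0$. Then $v(u)=\int\hat v(\xi)e^{-i\xi u}d\xi$ with $\hat v(\xi)\ll_A(1+|\xi|/m)^{-A}$. Put
$$D_v(x)=\sum_{j\ge1}v\Big(\frac{\log j}L\Big)\frac{z(j)}{j^{1/2+ix/N}},$$
and let $R_v(x)$ be the same sum over the integers with no prime factor at most $X$. Thus
$$D_v(x)=\int\hat v(\xi)\,\zeta_{1,T}(x+\xi N/L)\,d\xi,\qquad R_v(x)=\int\hat v(\xi)\,\zeta_{X,T}(x+\xi N/L)\,d\xi.\tag{4.5}$$
We have $N/L=e^{-m-s}$ and $\|\zeta_{X,T}\|^2\ll e^s$. Lemma 4.1 and Minkowski's inequality therefore give
$$\|MD_v(x)-\widetilde Z(x)R_v(x)\|\ll m^4e^{-s}\,e^{(m+s)/2}(1+|x|)^2.\tag{4.6}$$

Fix an even smooth probability density $\varphi$ supported in $[-1,1]$. For $y$ near $1/2$, let $v_y(u)=\int_{m(u-y)}^\infty\varphi$ for $u\ge0$, with a fixed smooth cutoff for $u<0$. For the choice $v=v_{1/2-3/m}$, write $D=D_v$ and $R=R_v$. These have length at most $T^{1/2-2/m}$. Set
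$$G(x)=|R(x)|^2/\|R\|^2 .$$
For $Y\ge X^2$, the number of integers up to $Y$ with no prime factor at most $X$ is $\asymp Y/\log X$. Hence
$$\|R\|^2\asymp e^s,\qquad\|R_v\|^2\ll e^s/m\quad\text{if }v\text{ is supported in }|u-\tfrac12|\le\tfrac4m.\tag{4.7}$$

**Lemma 4.2.** *For $|x|,|x'|\le m$ we have $\mathbf EG(x)G(x')\ll e^{5s}$. If also $|x-x'|\ge e^{-m/2}$, then $\mathbf EG(x)G(x')=1+O(e^{-m/10})$.*

*Proof.* The first bound follows from (4.5) and $\mathbf E|\zeta_{X,T}|^4\ll e^{4s}$.

For the second, insert (4.5) four times. The range where some $|\xi|$ exceeds $e^{m/4}$ contributes $O(e^{-m})$. In the remaining range we evaluate $\zeta_k=\zeta_{X,T}(y_k)$ at points $y_1,y_2=x+O(e^{-3m/4})$ and $y_3,y_4=x'+O(e^{-3m/4})$. Multiplying the local factors gives
$$\mathbf E[\zeta_1\bar\zeta_2\zeta_3\bar\zeta_4]=\mathbf E[\zeta_1\bar\zeta_2]\,\mathbf E[\zeta_3\bar\zeta_4]\,\exp\Big(\sum_{X<p\le T}\frac{p^{i(y_4-y_1)/N}+p^{i(y_2-y_3)/N}}p+O(1/X)\Big).$$
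By (4.2) the exponent is $O(e^{-m/2})$. The total error is therefore $O(m^4e^{2s-m/2})$. ∎

### 4.3. A Gaussian approximation

In this subsection and the next, we restrict the integral defining $\mathsf Y_0$ to $[N^{-1/2},1]$. This changes $\mathsf Y_0$ by $o(1)$ in probability, uniformly on $|x|\le m$. Put $\delta=e^{-10r}$.

**Lemma 4.3.** *Let $\vec Y$ be a vector of $d\le e^{4r}$ values $Y_j(x)$, with $0\le j\le m$ and $|x|\le m$. Let $\vec{\mathsf Y}$ be the corresponding Gaussian vector. Let $H\ge0$ be a polynomial in the $z_p$ with $p>X$, of length at most $T^{1-2/m}$, with $\mathbf EH=1$. Under $H\,d\mathbb P^*$, one can couple $\vec Y$ with $\vec{\mathsf Y}$ so that $\|\vec Y-\vec{\mathsf Y}\|_\infty\le\delta$ outside an event of probability $O(e^{-m^2})$.*

*Proof.* Let $\vec\epsilon$ have independent coordinates, with density proportional to
$$\Big(\frac{\sin(10u/\delta)}{10u/\delta}\Big)^{2m^2}.$$
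Then $\mathbb P(\|\vec\epsilon\|_\infty>\delta/2)\ll e^{-m^2}$. So it suffices to show that $\vec Y+\vec\epsilon$ and $\vec{\mathsf Y}+\vec\epsilon$ are within $O(e^{-m^2})$ in total variation.

For a Borel set $A$, put $\Psi(y)=\mathbb P(y+\vec\epsilon\in A)$. This function is bounded by $1$ and has exponential type $\Omega=20m^2/\delta$ in each variable. By Bernstein's inequality, $|\partial^\alpha\Psi|\le\Omega^{|\alpha|}$.

Let $k$ be an even integer with $k\asymp e^{30r}$. Then $\Psi$ differs from its Taylor polynomial of degree $k-1$ by at most $(\Omega d)^k\sum_jy_j^k/k!$. Since $X^k\le T^{1/m}$, (4.1) applies to the Taylor polynomial and to this majorant, each multiplied by $H$. Under $\mathbf P$, the variable $H$ is independent of $\vec Y$, and the coordinates of $\vec Y$ are subgaussian with variance $O(m)$. Hence
$$|\mathbb E^*[H\Psi(\vec Y)]-\mathbf E\Psi(\vec Y)|\ll d\,\big(C\Omega d\sqrt{m/k}\big)^k\ll e^{-m^2}.$$

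Next replace the $z_p$, one at a time, by standard complex Gaussians. The first two moments agree, so the total error is $O\big((\Omega d)^3\sum_{\log p>\sqrt N}p^{-3/2}\big)$. By (4.2), the resulting covariances differ from those of $\vec{\mathsf Y}$ by $O(e^{-cN^{1/4}})$. Interpolating between the two Gaussian laws costs $O((\Omega d)^2e^{-cN^{1/4}})$. Both errors are $O(e^{-m^2})$, because $N\ge m^{10}$. ∎

### 4.4. Convergence to critical chaos

Write $Y_0^-=\min(Y_0,m^{3/2})$, and put
$$u(x)=\sqrt m\,e^{2Y_0^-(x)+2S_m(x)-m}.$$
Since $\|Y_0'(x)\|\ll1$, with probability $1-o(1)$ we have $Y_0^-=Y_0$ on $[-m,m]$. Sans serif letters will denote the corresponding quantities built from the Gaussian fields, with $G$ replaced by $1$.

**Lemma 4.4.** *Under $\mathbb P^*$ we have $u(x)G(x)\mathbf 1_{|x|\le m}\,dx\Rightarrow\eta$.*

*Proof.* Fix a continuous $f$ with $|f|\le w$. All integrals in $x$ below are over $[-m,m]$. By Lemma 1.2, it suffices to couple the two models so that $\int fuG-\int f\mathsf u\to0$ in probability.

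Put $\beta_j=S_j-j$ and $g_j=j^{1/10}$, so that $g_r\ge\log^2m$. Let $\kappa(a)=\min(1,\max(0,-a))$, and define the barrier cutoff
$$J(x)=\kappa\Big(\max_{r\le j\le m}(\beta_j(x)+g_j)\Big).$$
Let $(b_j)_{j\ge0}$ be a centred Gaussian random walk started at $0$, with step variance $1/2$. This is the law of $(\mathsf S_j(x)-j)$ after tilting by $e^{2\mathsf S_m(x)-m}$. Define
$$u_r=\sqrt m\,e^{2Y_0^-+2S_r-r}\,q(\beta_r),\qquad q(a)=\mathbb E\,\kappa\Big(\max_{r\le j\le m}(a+b_{j-r}+g_j)\Big).$$
Then $\mathsf u_r=\mathbb E[\mathsf u\mathsf J\mid\mathsf Y_0,\dots,\mathsf Y_r]$. The function $q$ is $1$-Lipschitz, lies in $[0,1]$, and vanishes for $a\ge-g_r$.

Every functional to which we apply Lemma 4.3 in Steps 1 and 2 is bounded by $e^{O(m^{3/2})}$. The exceptional events thus contribute $O(e^{-m})$, and we omit them.

*Step 1: $\int fuG(1-J)\to0$ in probability.* Put $b=5\log m$. Apply (4.3) to the sum whose real part is $S_j$, with $V=j+O(m^{-10})$, $a=j+b$ and $l=\lceil a^2/V\rceil\ll m$. The resulting bound is $O(m^{5/2}e^{-2b})$. So with probability $1-o(1)$ we have $\beta_j(x)\le b$ for all $j\le m$ and $|x|\le m$.

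The standard ballot estimates [Sh, Appendix A] state that, for $a,a'\ge1$,
$$\mathbb P\big(\max_{k\le j}b_k\le a\big)\ll\frac a{\sqrt{j+1}},\qquad\mathbb P\big(\max_{k\le j}b_k\le a,\ b_j\ge a-a'\big)\ll\frac{aa'^2}{j^{3/2}}.$$
If $J(x)<1$, then $\beta_j(x)>-g_j-1$ for some $j\in[r,m]$. Apply Lemma 4.3 with $H=G(x)$, tilt, and use the Markov property at time $j$. This gives
$$\mathbb E^*\big[uG(1-J);\ \max_j\beta_j\le b\big]\ll(1+|x|)^2\sqrt m\sum_{j=r}^m\frac{b\,g_j^3}{j^{3/2}\sqrt{m-j+1}}\ll\frac{(1+|x|)^2\,b}{r^{1/5}} .$$
Since $b/r^{1/5}\to0$, integration against $w$ completes the step.

*Step 2: $\int f\Delta\to0$ in $L^2(\mathbb P^*)$, where $\Delta=uJG-u_r$.* Consider two points $x,x'$ at distance $h$. We mark quantities evaluated at $x'$ with a prime. For $j\ge1$,
$$\rho_j:=\mathbb E\mathsf Y_j\mathsf Y_j'=\frac12\int_{e^{j-1}}^{e^j}\frac{\cos(hv)}v\,dv\ll\min(1,e^{-j}/h).$$
Also $\mathbb Ee^{2\mathsf Y_0+2\mathsf Y_0'}\le m^{O(1)}$.

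Suppose first that $h\ge e^{-r}$. In the Gaussian model, condition on $\mathsf Y_0,\dots,\mathsf Y_r$, and tilt by $e^{2\mathsf Y_j+2\mathsf Y_j'}$ for all $j>r$. The normalizing constant differs from its value in the independent case by the factor $\exp(4\sum_{j>r}\rho_j)=1+O(e^{-r}/h)$. The tilted pair $(\mathsf Y_j,\mathsf Y_j')$ has means $1+2\rho_j$. Its law is within $O(|\rho_j|)$, in total variation, of that of two independent $N(1,1/2)$ variables.

The conditional covariance of $\mathsf u\mathsf J$ and $\mathsf u'\mathsf J'$ is therefore
$$\ll\frac{e^{-r}}h\,m\,e^{2\mathsf Y_0+2\mathsf Y_0'}\,e^{2\mathsf S_r-r}\,e^{2\mathsf S_r'-r}\,\mathbf 1\{\mathsf S_r'\le r-g_r\}.$$
The last two factors together are at most $e^{r-2g_r}$. So the Gaussian counterpart of $\mathbb E^*[\Delta\Delta']$ is $O(m^{O(1)}e^{-2g_r}/h)$.

Now expand $\Delta\Delta'$ into four terms. Apply Lemma 4.3 to them with $H$ equal to $GG'/\mathbf E[GG']$, $G$, $G'$ and $1$, respectively. The coupling changes each exponential by a factor $1+O(m\delta)$, and changes $J$ and $q(\beta_r)$ by $O(m\delta)$. With the cutoffs removed, each of the four Gaussian expectations is at most $m^{O(1)}\exp(4\sum_j|\rho_j|)\ll m^{O(1)}e^{2r}$. Together with Lemma 4.2, this gives
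$$\mathbb E^*[\Delta\Delta']\ll m^{O(1)}\big(e^{-2g_r}/h+e^{-8r}\big).$$
The integral of this bound over the pairs with $h\ge e^{-r}$ tends to zero.

Suppose next that $h<e^{-r}$, and put $j=\min(m,\lceil\log(1/h)\rceil)$. The pairs with a given $j$ have measure $O(me^{-j})$. Where $J'\ne0$ we have $e^{2S_j'-j}\le e^{j-2g_j}$. Moreover
$$\mathbb E\,e^{2\mathsf S_m-m}\,e^{2(\mathsf S_m'-\mathsf S_j')-(m-j)}=\exp\Big(4\sum_{j<k\le m}\rho_k\Big)\ll1 .$$
Lemmas 4.2 and 4.3 now give
$$\mathbb E^*[uJG\,u'J'G']\ll m^{O(1)}e^{j-2g_j}\big(1+e^{5s}\mathbf 1_{j>m/2}\big).$$
In the same way, $\mathbb E^*[u_ru_r']\ll m^{O(1)}e^{r-2g_r}$. The two mixed terms satisfy this last bound as well, on using the cutoff in $u_r$. Since $g_r\ge\log^2m$ and $s=o(m^{1/10})$, the pairs with $h<e^{-r}$ also contribute $o(1)$.

*Step 3: coupling the first $r$ scales.* Steps 1 and 2 show that $\int fuG-\int fu_r\to0$ in probability. The same arguments in the Gaussian model show that $\int f\mathsf u-\int f\mathsf u_r\to0$ in probability.

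Apply Lemma 4.3, with $H=1$, to the values of $Y_0,\dots,Y_r$ on a grid of mesh $e^{-3r}$ in $[-m,m]$. By (4.3) with $l=1$, the derivatives in $x$ of $Y_0$ and $S_r$ are bounded by $e^{2r}$ on $[-m,m]$ with probability $1-o(1)$. The same holds for the Gaussian fields. In this coupling, therefore, with probability $1-o(1)$,
$$\sup_{|x|\le m}\big(|Y_0-\mathsf Y_0|+|S_r-\mathsf S_r|\big)\ll e^{-r}.$$
On that event,
$$\Big|\int f(u_r-\mathsf u_r)\Big|\ll e^{-r}\sqrt m\int we^{2\mathsf Y_0+2\mathsf S_r-r}.$$
The right side has mean $O(e^{-r}\sqrt m)$, which tends to zero. ∎

### 4.5. Returning to the zeta function

*Proof of Proposition 1.4.* Put $\varkappa=\sqrt m\,e^{-m}/\|R\|^2$ and $c_T(\tau)=\varkappa|M|^2/2$. By (4.1), (4.6), (4.7) and Lemma 4.1, every admissible $v$ satisfies
$$\mathbb E^*\varkappa|MD_v(x)|^2\ll\sqrt m\,(1+|x|)^4\big(e^{-s}\|R_v\|^2+m^8e^{-2s}\big).\tag{4.8}$$
In particular $\int_{|x|>m}\varkappa|MD|^2w\to0$ in mean. On $[-m,m]$, (4.6) lets us replace $MD$ by $\widetilde ZR$. By Lemma 4.1, $\varkappa|\widetilde ZR|^2=(1+o(1))uG$ there, uniformly in probability. Lemma 4.4 thus gives
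$$\varkappa|MD(x)|^2dx\Rightarrow\eta.\tag{4.9}$$
As explained after (4.1), this also holds for the $\tau$ of the proposition.

Let $t=\tau+x/N\in[T,2T]$, and let $\chi=\chi(1/2+it)$ be the factor in the functional equation. For $ab=t/2\pi$ with $a,b\ge1$, the approximate functional equation [Ti, Theorem 4.15] reads
$$\zeta(\tfrac12+it)=\sum_{j\le a}j^{-1/2-it}+\chi\sum_{j\le b}j^{-1/2+it}+O(a^{-1/2}+b^{-1/2}).$$
Put $y=\log(t/2\pi)/2L=1/2+O(1/L)$. Take $a=T^{y+\alpha/m}$ and average over $\alpha$ with density $\varphi$. This gives
$$\zeta(\tfrac12+it)=D_{v_y}(x)+\chi\overline{D_{v_y}(x)}+O(T^{-1/5}).$$
The error term is harmless, since $\|M\|^2\ll N$.

We next remove the dependence on $y$. We have
$$|D_{v_y}-D|\le|D_{v_{1/2}-v_{1/2-3/m}}|+m\int_{|y'-1/2|\le1/m}|D_{m^{-1}\partial_{y'}v_{y'}}|\,dy' .$$
The weights on the right are admissible and are supported in $|u-1/2|\le4/m$. By (4.7) and (4.8), the square of the right side, multiplied by $\varkappa|M|^2$ and integrated against $w$, has mean $O(m^{-1/2})$. So in the definition of $\nu_T$ we may replace $|\zeta|^2$ by
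$$|D+\chi\bar D|^2=2|D|^2+2\Re(\bar\chi D^2).$$

This is at most $4|D|^2$, so (4.9) controls the tails. It remains to show that $\varkappa|M|^2\int f\bar\chi D^2dx\to0$ in probability for each $f\in C_c^\infty(\mathbb R)$.

On the support of $f$, Stirling's formula shows that $\bar\chi$ is a unimodular constant times $e^{ix\log(\tau/2\pi)/N}(1+O(1/T))$. Every frequency of $e^{ix\log(\tau/2\pi)/N}D(x)^2$ is at least $(4L/m-2)/N\ge e^m$. Write $f=f_1+f_2$, where $f_1$ has spectrum in $(-e^m,e^m)$ and $|f_2|\ll e^{-m}w$. The contribution of $f_1$ to the main term vanishes. What remains is $O(e^{-m})\int\varkappa|MD|^2w$, which tends to zero in probability by (4.9). ∎

## 5. The microscopic limit: proof of Theorem 1.1

*Proof of (i).* The process $\Pi_T$ is stationary with intensity $1/2\pi$. So the family $(\Pi_T)$ is tight, and each subsequential limit $\Pi$ is stationary with intensity at most $1/2\pi$. We verify the remaining hypothesis of Theorem 1.3.

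By Gauss quadrature, the zeros of $P_n$ carry a positive measure that agrees with $|\zeta(1/2+it)|^2dt$ on $[T,2T]$ for all polynomials of degree less than $2n$. Put $N=n/T$ and $\tau=t(\vartheta)$. Multiply both measures by $c_T(\tau)$. Lift them to $\mathbb R$ by placing a copy of the mass at $t$ on every $x$ with $t(\vartheta+x/2n)=t$. Call the lift of the quadrature $\sigma_T$, and the lift of the weight $\mu_T$. Then $\sigma_T$ is carried by $\Pi_T$.

Suppose that $f\ll w$ has spectrum in $(-1,1)$. By Poisson summation,
$$\sum_\pm\sum_{k\in\mathbb Z}f\big(2n(\pm\theta+2\pi k-\vartheta)\big)$$
is an even trigonometric polynomial in $\theta$ of degree less than $2n$. It is therefore a polynomial in $t(\theta)$ of degree less than $2n$, and so
$$\int f\,d\sigma_T=\int f\,d\mu_T.\tag{5.1}$$

We next find the limit of $\mu_T$. For any continuous $f\ll w$ we have $\int f\,d\mu_T=\int F_T\,d\nu_T$, where $F_T(y)$ is the sum of $f(x)$ over the solutions of $t(\vartheta+x/2n)=\tau+y/N$. These solutions form at most two progressions of difference $4\pi n$. They satisfy $|x|\ge4|y|$, and they exist only when $|y|\le n$. Hence $F_T\ll w$. If $\sin\vartheta\ne0$, then $F_T(y)\to f(4y/\sin\vartheta)$ locally uniformly.

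Applying Proposition 1.4 with $\vartheta$ conditioned to lie in an interval shows that $\nu_T$ is asymptotically independent of $\vartheta$. Thus $\mu_T\Rightarrow\eta'$, where $\eta'$ is an independent dilation of $\eta$. By Lemma 1.2, $\eta'$ has the law of $\eta$ up to a random constant factor.

Now take $f$ in (5.1) to be the convolution of $w$ with a Schwartz probability density whose spectrum lies in $(-1,1)$. Then $f\asymp w$, so $\int w\,d\sigma_T$ is tight. Pass to a further subsequence and apply Skorokhod's theorem. We may then assume that, almost surely, $w\mu_T\to w\eta'$ weakly, $\Pi_T\to\Pi$ and $\sigma_T\to\sigma$ vaguely, and $\int w\,d\sigma_T$ is bounded.

The measure $\sigma$ is carried by $\Pi$, and (5.1) passes to the limit for all Schwartz functions with spectrum in $(-1,1)$. By Theorem 1.3, $\Pi$ is the sine process.

Since no intensity is lost in the limit, the Palm distributions converge too. This gives the statement about gaps. ∎

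*Proof of (ii).* The passage from zeros to functions follows the approach of Aizenman and Warzel [AW] and Sodin [So]. Put $h_T=-p_T'/p_T$. The trigonometric polynomial $p_T$ has only real zeros, and $h_T(z)\to i/2$ as $\Im z\to\infty$. For $R>0$,
$$\frac{p_T(z)}{p_T(0)}=e^{-zh_T(iR)}\prod_{y\in\Pi_T}\Big(1-\frac zy\Big)e^{z/(y-iR)},\qquad\Im h_T(iR)=\sum_{y\in\Pi_T}\frac R{y^2+R^2}.$$
The same identities hold for $\xi_\Sigma$.

Fix $R$. The tails of the product and of the sum are controlled by the intensity, so by (i) both converge in law to their counterparts for $\Sigma$. The sum is nonnegative and has mean $1/2$, as does its limit, so it is uniformly integrable. With (3.1), this gives
$$\lim_{R\to\infty}\lim_{T\to\infty}\mathbb E\,\big|\Im h_T(iR)-\tfrac12\big|=0 .$$

As a function of $e^{i\vartheta}$, the quantity $h_T(iR)-i/2$ extends analytically to the unit disc and vanishes at the origin. Kolmogorov's weak type inequality for conjugate functions therefore gives
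$$\mathbb P\big(|h_T(iR)-i/2|>\varepsilon\big)\ll\varepsilon^{-1}\,\mathbb E\,\big|\Im h_T(iR)-\tfrac12\big| .$$
So $h_T(iR)\to i/2$ in probability, as first $T\to\infty$ and then $R\to\infty$. By (3.1), $-(\xi_\Sigma'/\xi_\Sigma)(iR)$ has the same limit. Comparing the product formulas for $p_T$ and $\xi_\Sigma$ proves (ii). ∎
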